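# Betti numbers of real hypersurfaces beyond the tropical limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Renaudineau and Shaw bounded the Betti numbers of a real hypersurface near a non-singular tropical limit by its Hodge numbers. We study the underlying question for arbitrary hypersurfaces of large degree in an arbitrary real projective manifold. We prove a family of Hodge-theoretic inequalities valid for all of them, which extends the Petrovsky–Oleinik inequality. We show that every such manifold with a real point contains asymptotically maximal hypersurfaces. For the middle half of the homological degrees, we show that a single Betti number can reach the Smith–Thom bound up to a factor of order $\sqrt n$, where $n$ is the ambient dimension. Finally, we disprove the degeneration conjecture of Renaudineau and Shaw.

## 1. Introduction

Throughout, $X$ is a smooth, geometrically connected, real projective variety of dimension $n\ge2$ with $\mathbb RX\ne\emptyset$, and $L$ is an ample real divisor. Put
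$$N=n-1,\qquad V_d=(L^n)\,d^n .$$
Hypersurfaces $Z\in|dL|$ are smooth and real. Betti numbers are taken over $\mathbb F_2$, and $b_*$ is their sum. Constants in $O(d^{n-1})$ depend only on $(X,L)$.

Let $e_{n,p}$ be the probability that the sum of $n$ independent uniform variables on $[0,1]$ has integer part $p$. Put $E_n(t)=\sum_p e_{n,p}t^p$. The Riemann–Roch and Lefschetz theorems give
$$b_*(\mathbb CZ)=V_d+O(d^{n-1}),\qquad h^{p,N-p}(Z)=e_{n,p}V_d+O(d^{n-1}).\tag{1}$$
The largest $e_{n,p}$ is asymptotic to $\sqrt{6/(\pi n)}$. If $p/n\to\alpha\neq\frac12$, then $e_{n,p}$ decays exponentially.

The Smith–Thom inequality says that $\delta(Z)=b_*(\mathbb CZ)-b_*(\mathbb RZ)$ is non-negative. We call a sequence $Z_d\in|dL|$ *asymptotically maximal* if $\delta(Z_d)=O(d^{n-1})$. The asymptotic form of [RS, Question 1.1], a part of Hilbert's sixteenth problem, asks for the numbers
$$\beta_q(X,L)=\limsup_{d\to\infty}\ \max_{Z\in|dL|}\frac{b_q(\mathbb RZ)}{V_d}.$$

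### Previous results

**Restrictions.** Smith–Thom and Poincaré duality give $\beta_q\le\frac12$ for $q\ne N/2$. For even $N$, the Petrovsky–Oleinik inequality [PO, Kha] improves this to $(1+e_{n,N/2})/4$. For odd $N$, I know of no earlier improvement on $\frac12$. Renaudineau and Shaw [RS] proved $b_q\le h^{q,N-q}+h^{q,q}$ for primitive patchworks in smooth compact toric varieties.

**Constructions in $\mathbb P^n$.** Itenberg and Viro [IV] constructed hypersurfaces with
$$b_q(\mathbb RZ_d)=e_{n,q}d^n+O(d^{n-1})\quad\text{for all }q.\tag{2}$$
Bihan [Bi] obtained recursive lower bounds for $\beta_0$. Together with Brugallé's curves [Br], his work gives $\beta_0\ge\frac38$ and $\beta_1\ge\frac34$ for $n=3$. Arnal [Ar] proved $\beta_q>e_{n,q}$ for $n\ge3$. He also constructed asymptotically maximal families with Gaussian Betti profiles, which give $\beta_q$ of order at least $n^{-1/2}$ for $q=N/2+O(\sqrt n)$.

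**Other varieties.** Sequences with $\delta(Z_d)=o(d^n)$ were known in toric varieties [Be] and in surfaces [GW]. Ancona [An] proved $\beta_q(X,L)>0$ in general. He recorded the existence of such sequences in an arbitrary $X$ as an open problem.

### New results

**Theorem A (higher Petrovsky inequalities).** Let $0\le k\le N$ and $k\equiv N\pmod 2$. Every $Z\in|dL|$ satisfies
$$\left|\sum_{q=0}^N(-1)^q\Big(1-\frac{2q}N\Big)^k b_q(\mathbb RZ)\right|\ \le\sum_{|2p-N|\le k}h^{p,N-p}(Z)+\frac kN\,\delta(Z)+O(d^{n-1}).$$

The case $k=0$ is the Petrovsky–Oleinik inequality, up to the error term. For the other parity of $k$, the left side vanishes by Poincaré duality.

**Corollary A′.**

1. If $N\ge3$ is odd, then
$$\beta_0(X,L)\le\frac{2Ne_{n,n/2}+N-2}{4(N-1)}<\frac12 .$$
In particular, a threefold of degree $d$ in $\mathbb{RP}^4$ has at most $\frac{15}{32}d^4+O(d^3)$ components.
2. If $n\to\infty$ and $q/n\to\alpha\ne\frac12$, then $\beta_q(X,L)\le\frac14+o(1)$, uniformly in $(X,L)$.

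The next theorem solves the problem recorded by Ancona.

**Theorem B.** For every $(X,L)$ there is an asymptotically maximal sequence $Z_d\in|dL|$, defined for all large $d$. It can be chosen so that $b_q(\mathbb RZ_d)=h^{q,N-q}(Z_d)+O(d^{n-1})$ for all $q$.

**Theorem C.** There is an absolute constant $\kappa>0$ with the following property. For every $(X,L)$ and every integer $q\in[N/4,\,3N/4]$, some asymptotically maximal sequence satisfies
$$b_q(\mathbb RZ_d)\ge\frac{\kappa}{\sqrt n}V_d-O(d^{n-1}).$$

This determines $\beta_q$ within a factor $O(\sqrt n)$ for half of all degrees $q$. If $q/n\to\alpha\in[\frac14,\frac34]\setminus\{\frac12\}$ within this range, these Betti numbers exceed the Hodge bound of [RS] by a factor exponential in $n$.

Finally, [RS, Conjecture 1.10] asserts that the spectral sequence of a compact primitive patchwork degenerates at the second page. Chenal [Ch] showed that this is equivalent to a real Lefschetz property.

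**Theorem D.** The conjecture fails in $\mathbb P^n$ for every $n\ge4$. More precisely, there is a primitive patchwork for which
$$\partial_{r}\colon E^r_{q,q}\to E^r_{q-1,q+r},\qquad r=N-2q+1,$$
is non-zero for every $1\le q<N/2$.

The exact values of $\beta_q$ remain open for $n\ge3$. In particular, these results do not decide whether $\beta_0$ decays exponentially with $n$.

## 2. Proof of Theorem A

The classical method [PO, Kho] uses the Euler–Jacobi residue formula to find a large isotropic subspace for a quadratic form on a set of critical points. The new step is to tensor that form with powers of the Hessian. Its signature then sees the Morse indices themselves, and not only their parities.

### Step 1. A pencil

Fix general real sections $s_0,\dots,s_n$ of a very ample multiple of $L$. Put
$$x_i=s_i/s_0,\qquad h=x_n,\qquad X_\infty=\{s_0=0\},\qquad\Lambda=\{s_0=s_n=0\}.$$
Fix a non-zero real rational section $\theta$ of $L$. Dividing by $\theta^j$, we regard $R_j=H^0(X,jL)$ as a space of real rational functions. Write $\partial_i=\partial/\partial x_i$.

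There are an integer $a$ and a non-zero $\varphi\in R_a$ such that:

- $D_i=\varphi\,\partial_i$ maps $R_j$ into $R_{j+a}$, for all $i$ and $j$;
- $\varphi\,dx_1\wedge\dots\wedge dx_n$ is a regular section of $K_X+aL$.

Indeed, an element of $R_j$ is locally $G/\psi^j$, with $G$ regular and $\psi$ a fixed rational function. The function $\psi^j\partial_i(G/\psi^j)=\partial_iG-jG\,\partial_i\psi/\psi$ has poles bounded independently of $j$ and $G$, so one $\varphi$ clears all of them. Replacing $\varphi$ by $\varphi^2$, we assume that $a$ is even and that $\varphi\ge0$ at real points.

Let $U$ be a dense real Zariski open set on which $\theta$ and $\varphi$ are regular and invertible and the $x_i$ are local coordinates.

Let $Z=\{F=0\}$ with $F\in R_d$ and $d$ large. A small real perturbation of $F$ does not change the topology of $\mathbb RZ$. By Bertini's theorem for 1-jets, we may therefore assume that:

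- $Z$ is transverse to $X_\infty$ and to $\Lambda$;
- the critical points of $h$ on $\mathbb CZ\setminus X_\infty$ are non-degenerate and lie in $U$.

Writing $F_i=\partial_iF$, these points form the set
$$\Gamma=\{F=F_1=\dots=F_N=0\}\subset U(\mathbb C).$$
The Euler characteristic formula for a Lefschetz pencil gives $|\Gamma|=V_d+O(d^{n-1})$.

Let $\mathsf H=(\partial_i\partial_jF)_{i,j\le N}$. In the coordinates $x_1,\dots,x_N$, the Hessian of $h|_Z$ at a point of $\Gamma$ is $-\mathsf H/F_n$. Let $c_q$ be the number of real critical points of index $q$, and let $\operatorname{sig}$ denote signature.

Since $N+k$ is even, the quantity $\operatorname{sign}(\det \mathsf H)(\operatorname{sig}\mathsf H)^k$ is unchanged when $\mathsf H$ is multiplied by a non-zero real number. Hence
$$\Sigma:=\sum_q(-1)^q(N-2q)^kc_q=\sum_{p\in\Gamma(\mathbb R)}\operatorname{sign}(\det\mathsf H(p))\,(\operatorname{sig}\mathsf H(p))^k.\tag{3}$$

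### Step 2. A quadratic form

Put $d'=d+a$. The $n$ sections $\varphi F,D_1F,\dots,D_NF$ of $d'L$ vanish on $\Gamma$. Their Jacobian there is $(-1)^N\varphi^nF_n\det\mathsf H\ne0$.

They may have further common zeros outside $U$. We therefore replace them by sufficiently close general real sections $G_0,\dots,G_N$. The common zero set $\Gamma'$ of these consists of $(L^n)d'^{\,n}$ simple points of $U$. Each point of $\Gamma$ has a nearby point of $\Gamma'$, which is real exactly when the original point is. There are only $O(d^{n-1})$ other points in $\Gamma'$.

Let $J$ be the Jacobian of the $G_i$ with respect to the $x_i$. The global residue theorem [GH, Chapter 5.1] gives
$$\sum_{p\in\Gamma'}\frac{\varphi(p)g(p)}{J(p)}=0\qquad\text{for all }g\in R_{nd'-a}.\tag{4}$$

Define the symmetric matrix $\widetilde{\mathsf H}_{ij}=\frac12(D_iD_j+D_jD_i)F$ for $i,j\le N$. Its entries lie in $R_{d+2a}$, and it equals $\varphi^2\mathsf H$ on $\Gamma$.

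Let $Q$ be the real vector space of maps $\Gamma'\to(\mathbb C^N)^{\otimes k}$ that commute with conjugation. Its dimension is $N^k|\Gamma'|$. Define a real symmetric form on $Q$ by
$$\Phi(u,v)=(-1)^N\sum_{p\in\Gamma'}\frac{\varphi\,D_nF}{J}(p)\ \widetilde{\mathsf H}(p)^{\otimes k}\big(u(p),v(p)\big).$$
This is an orthogonal sum over the real points and the conjugate pairs of $\Gamma'$. A conjugate pair contributes signature zero. At the points near $\Gamma$, the scalar factor, including $(-1)^N$, is close to $\varphi^{2-n}/\det\mathsf H$. Signature is multiplicative under tensor products, so (3) gives
$$\operatorname{sig}\Phi=\Sigma+O(d^{n-1}),\qquad\dim\ker\Phi=O(d^{n-1}).$$

### Step 3. An isotropic subspace

Define the integer $j$ by $2j=(N-k)d+(N-1-2k)a$. If $u$ and $v$ have entries in $R_j$, then $D_nF\cdot\widetilde{\mathsf H}^{\otimes k}(u,v)$ lies in $R_{nd'-a}$. By (4), the restrictions of such maps to $\Gamma'$ form an isotropic subspace. Its dimension is $N^k\iota$, where $\iota$ is the rank of the restriction of $R_j$ to $\Gamma'$.

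We compute $\iota$ from the Koszul resolution of the ideal sheaf of $\Gamma'$, twisted by $jL$. For $0<i<n$, the dimension of $H^i(X,mL)$ is bounded independently of $m\in\mathbb Z$. The resolution has $n$ terms, so the groups $H^n$ lie in positive total degree and do not contribute to $H^0$. Therefore
$$\begin{aligned}
\iota&=\sum_i(-1)^i\binom ni h^0\big((j-id')L\big)+O(1)\\
&=\frac{V_d}{n!}\sum_i(-1)^i\binom ni\Big(\frac{N-k}2-i\Big)_+^n+O(d^{n-1})\\
&=V_d\sum_{p<(N-k)/2}e_{n,p}+O(d^{n-1}).
\end{aligned}$$
The last equality is the inclusion–exclusion formula for the distribution function of a sum of uniform variables.

A definite subspace meets an isotropic subspace trivially, so $|\operatorname{sig}\Phi|\le\dim Q-2N^k\iota+\dim\ker\Phi$. Using $e_{n,p}=e_{n,N-p}$ and (1), we obtain
$$\Big|\sum_q(-1)^q(1-2q/N)^kc_q\Big|\le\sum_{|2p-N|\le k}h^{p,N-p}(Z)+O(d^{n-1}).\tag{5}$$

### Step 4. Morse theory

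Blow up $\mathbb RZ$ along $\mathbb R(Z\cap\Lambda)$. Then $h$ extends to a map to $\mathbb{RP}^1$ with the same critical points. For large $T$, let $M$ be the preimage of $[-T,T]$ and let $M_-$ be the fibre over $-T$. The Morse inequalities read
$$\sum c_qt^q=\sum b_q(M,M_-)\,t^q+(1+t)\rho(t),$$
where $\rho$ has non-negative coefficients.

The fibre $M_-$ is diffeomorphic to $\mathbb R(Z\cap X_\infty)$. By Smith–Thom, this fibre and $\mathbb R(Z\cap\Lambda)$ have total Betti number $O(d^{n-1})$. The Gysin sequences and the exact sequence of the pair therefore give $b_q(M,M_-)=b_q(\mathbb RZ)+O(d^{n-1})$. Setting $t=1$, we get $2\rho(1)\le\delta(Z)+O(d^{n-1})$.

Now apply the linear functional $t^q\mapsto(-1)^q(1-2q/N)^k$. For $0\le q<N$, its value on $(1+t)t^q$ is at most $2k/N$ in absolute value. Together with (5), this proves Theorem A. ∎

### Proof of Corollary A′

We divide all Betti numbers by $V_d$ and omit terms that tend to zero with $d$.

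(1) Put $\psi_q=(-1)^q(1-2q/N)$ and $w=2e_{n,n/2}$. Then $w<1$ because $N\ge3$. Theorem A with $k=1$ gives $\sum(\psi_q+1/N)b_q\le w+1/N$. Adding $1-3/N$ times the inequality $\sum b_q\le1$ gives
$$\sum_q(\psi_q+1-2/N)\,b_q\le w+1-2/N .$$
All coefficients on the left are non-negative. Those of $b_0$ and $b_N=b_0$ equal $2-2/N$. This gives the stated bound. For $n=4$, use $e_{4,2}=11/24$.

(2) Fix $\eta>0$. For even $N$, put $\phi=1$. For odd $N$, use a fixed odd polynomial $\phi$ with $|\phi|\le1$ on $[-1,1]$ and $\phi(1-2\alpha)>1-\eta$. Applying Theorem A to each monomial of $\phi$ gives
$$\Big|\sum_i(-1)^i\phi(1-2i/N)\,b_i\Big|\le C_\phi\, n^{-1/2}.$$
For large $n$, the indices $q$ and $N-q$ are distinct, and their terms are equal. The other terms total at most $1-2b_q$ in absolute value. Hence $(4-2\eta)b_q\le1+C_\phi n^{-1/2}$. ∎

## 3. Cohomology that survives perturbation

For a manifold $M$, possibly non-compact or with boundary, put
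$$P(M)=\sum_q\operatorname{rank}\big(H^q_c(M)\to H^q(M)\big)\,t^q .$$
For compact $M$ this is the Poincaré polynomial. Inequalities between polynomials are coefficientwise. We use the following properties.

- If $K\subset M$ is open, then $P(K)\le P(M)$, because the map for $K$ factors through the map for $M$.
- $P$ is additive on finite disjoint unions and invariant under proper homotopy equivalence. By Künneth, $P(M\times M')\ge P(M)P(M')$.
- If $P(M)$ is finite, then $P(K)=P(M)$ for some relatively compact open $K\subset M$. It suffices that $K$ contain the supports of finitely many cocycles and of cycles dual to them. We call such a $K$ a *core*.

Consider a set of the form $\{f=0\}$, $\{g\le0\}$ or $\{f=0,\ g\le0\}$. Its *regular part* consists of the points at which the vanishing defining functions have independent differentials. For such a set, $P$ and cores always refer to the regular part.

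**Lemma 1 (stability).** Suppose that the defining functions are limits, in $C^\infty$ on compact sets, of functions depending on a parameter $\tau\to0$. Let $K$ be a relatively compact open subset of the regular part of the limit set. For small $\tau$, the regular part of the perturbed set contains an open subset diffeomorphic to $K$ and close to $K$.

*Proof.* Join the limit functions linearly to the perturbed ones. Near $\overline K$, the relevant differentials stay independent along this path. A partition of unity then gives a small time-dependent vector field whose flow carries the defining conditions to the perturbed ones. ∎

For a polynomial $A(t)$ attached to dimension $n\ge1$, write $A^*=t^{n-1}A(1/t)$.

**Lemma 2.** Let $0$ be a regular value of a polynomial $F$ on $\mathbb R^n$. Put $W_\pm=\{\pm F\ge0\}$ and $Y=\{F=0\}$. Up to an error of at most $1$ in each coefficient,
$$P(Y)\ge P(W_-)+P(W_+),\qquad P(W_+)\ge P(W_-)^* .$$

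*Proof.* By Mayer–Vietoris, the map $H^q(W_-)\oplus H^q(W_+)\to H^q(Y)$ has kernel of dimension at most $1$. Restriction to a closed subset preserves compact supports. This gives the first inequality.

The coboundary $H^q(W_-)\to H^{q+1}(\mathbb R^n,W_-)=H^{q+1}(W_+,Y)$ also has kernel of dimension at most $1$, and it preserves compact supports. By Poincaré–Lefschetz duality, the map $H_c^{q+1}(W_+,Y)\to H^{q+1}(W_+,Y)$ has the same rank as $H_c^{n-1-q}(W_+)\to H^{n-1-q}(W_+)$. This gives the second inequality. ∎

Call $A(t)$ a *one-sided profile in dimension $n$* if there are polynomials $F_d$ on $\mathbb R^n$, of degree at most $d$, with
$$P\{F_d\le0\}\ge d^nA-O(d^{n-1}).$$
Define *two-sided profiles* in the same way, using $\{F_d=0\}$. By Lemma 1 and Sard's theorem, we may always assume that $0$ is a regular value of $F_d$.

By Lemma 2, if $A$ is one-sided, then $A^*$ is one-sided and $A+A^*$ is two-sided.

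The polynomial $E_n$ is two-sided. This is clear for $n=1$. For $n\ge2$, remove a general hyperplane section from the hypersurfaces (2). By the exact sequences of the pair, each coefficient of $P$ drops by at most the total Betti number of that section, which is $O(d^{n-1})$.

## 4. Transfer to an arbitrary variety

The next proof uses the flag valuation from the theory of Newton–Okounkov bodies [LM, KK]. It shows that essentially the whole volume of $L$ can be used in an arbitrarily small neighbourhood of one real point.

**Proposition 3.** Let $B$ be a two-sided profile in dimension $n$. For all large $d$ there is $Z_d\in|dL|$ with
$$P(\mathbb RZ_d)\ge V_dB-O(d^{n-1}).$$

*Proof.* **A curve through a real point.** Let $L'=mL$ be very ample, and put $\nu=(L'^n)$. Choose real sections $s_1,\dots,s_N$ of $L'$ that cut out a smooth, geometrically connected curve $C$ with a real point $p$. This is possible because Bertini's conditions are dense, while having a transverse real zero is a non-empty open condition.

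Choose $s_0$ with $s_0(p)\ne0$. Put $z_i=s_i/s_0$ for $i\le N$, and complete these by $z_n$ to real local coordinates centred at $p$.

Let $k_0$ be at least twice the genus of $C$, and so large that $H^0(X,kL')\to H^0(C,kL')$ is onto for $k\ge k_0$. For $0\le a\le(k-k_0)\nu$, the divisor $kL'|_C-ap$ is base-point free. Hence there is a real section $\sigma_{k,a}$ of $kL'$ with
$$\sigma_{k,a}/s_0^k\equiv z_n^a\pmod{(z_1,\dots,z_N,z_n^{a+1})}.\tag{6}$$

**An affine model.** Let $F$, of degree at most $\ell$, realize $B$, and let $K$ be a core of $\{F=0\}$. Let $\Theta$ be a large multiple of the Chebyshev polynomial of degree $\nu$. It maps $\nu$ disjoint open intervals diffeomorphically onto an interval containing the last coordinates of all points of $\overline K$. So the regular zero set of
$$G(x)=F(x_1,\dots,x_N,\Theta(x_n))=\sum c_{\alpha,a}\,x_1^{\alpha_1}\cdots x_N^{\alpha_N}x_n^a$$
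contains $\nu$ disjoint open copies of $K$. Every monomial of $G$ satisfies $\nu|\alpha|+a\le\nu\ell$.

**Rescaling.** Put $k=\ell+k_0$ and $w=\nu\ell+1$. The bound on the monomials ensures that the following section is defined:
$$S_\tau=\sum c_{\alpha,a}\,\tau^{-w|\alpha|-a}\,s_1^{\alpha_1}\cdots s_N^{\alpha_N}\,\sigma_{k-|\alpha|,a}\in H^0(X,kL').$$
Substitute $z_i=\tau^wx_i$ for $i\le N$ and $z_n=\tau x_n$. By (6) and $w>a$, the function $S_\tau/s_0^k$ converges to $G$ in $C^\infty$ on compact sets as $\tau\to0$. By Lemma 1, for small $\tau$ the regular real zero set of $S_\tau$ contains $\nu$ disjoint open copies of $K$, arbitrarily close to $p$.

**All degrees.** Write a large $d$ as $mk+r$, with $r$ bounded and $rL$ base-point free. Multiply $S_\tau$ by a real section of $rL$ that does not vanish at $p$. Then perturb the product to a real section with smooth zero locus $Z_d$. By Lemma 1,
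$$P(\mathbb RZ_d)\ge\nu P(K)\ge\nu\ell^nB-O(\ell^{n-1}).$$
Since $\nu\ell^n=V_d+O(d^{n-1})$, the proposition follows. ∎

If $B(1)=1$, then Smith–Thom and (1) force $P(\mathbb RZ_d)=V_dB+O(d^{n-1})$, so the sequence is asymptotically maximal. Taking $B=E_n$ proves **Theorem B**.

## 5. Proof of Theorem C

We use Bihan's doubled hypersurfaces [Bi]. He applied them to $b_0$ in all dimensions and to $b_1$ of surfaces, and the constant term of the next formula is an instance of his recursion. We keep track of every degree and choose the side at each iteration.

**Proposition 4.** Let $A_0=1$, and let $A_l$ be a one-sided profile in dimension $l$ for $1\le l<n$. Then
$$\sum_{j=1}^n2^{-j}E_jA_{n-j}$$
is a one-sided profile in dimension $n$.

*Proof.* Put $k=\lfloor d/2\rfloor$. For $1\le j\le n$, choose polynomials as follows:

- $f_j$ in $j$ variables, of degree at most $k-1$, realizing the two-sided profile $E_j$;
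- $g_j$ in $n-j$ variables, of degree at most $2k-1$, realizing $A_{n-j}$, with $g_n=-1$.

After translations, the sets $\{f_j=0\}$ and $\{g_j\le0\}$ have cores $K_j$ and $K'_j$ whose closures lie in the open positive orthants. Homogenize:
$$\hat f_j=x_j^k\,f_j\Big(\frac{x_0}{x_j},\dots,\frac{x_{j-1}}{x_j}\Big),\qquad \hat g_j=x_j^{2k}\,g_j\Big(\frac{x_{j+1}}{x_j},\dots,\frac{x_n}{x_j}\Big).$$
Both forms are divisible by $x_j$. For small $\tau>0$, put
$$f=\sum_{i=1}^n\tau^{-i}\hat f_i(x_0,\dots,x_i),\qquad g=\sum_{i=1}^n\tau^{i}\,\hat g_i(\tau^{-2i}x_i,\dots,\tau^{-2n}x_n).$$

**Products inside $\{f=0,\ g\le0\}$.** For each $j$, parametrize the positive orthant of $\mathbb{RP}^n$ by
$$x_i=y_i\ \ (i\le j),\qquad x_i=\tau^{2(i-j)}y_i\ \ (i\ge j),\qquad y_j=1 .$$
In both $\tau^jf$ and $\tau^{4kj-j}g$, the $i$-th summand is $O(\tau^{|i-j|})$. Here we use divisibility by $x_i$, for $i>j$ in the first sum and for $i<j$ in the second. Hence, as $\tau\to0$,
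$$\tau^jf\to f_j(y_0,\dots,y_{j-1}),\qquad \tau^{4kj-j}g\to g_j(y_{j+1},\dots,y_n).$$
By Lemma 1, the regular part of $\{f=0,\ g\le0\}$ contains an open copy of $K_j\times K'_j$.

These copies are disjoint for small $\tau$. Indeed, $x_{j+1}/x_j$ has order $\tau^2$ on the $j$-th copy and order $1$ on the later ones. Fix such a $\tau$ and set $x_0=1$. Then
$$P\{f=0,\ g\le0\}\ge\sum_jk^j(2k)^{n-j}E_jA_{n-j}-O(d^{n-1}).\tag{7}$$

**Thickening.** Choose a relatively compact open subset $\Omega$ of the regular part of $\{f=0\}$ such that $M=\Omega\cap\{g\le0\}$ is a core of $\{f=0,\ g\le0\}$. A neighbourhood of $\Omega$ is a product $\Omega\times(-\eta,\eta)$, with $f$ as the second coordinate. Substitute $f=\sqrt\varepsilon\,u$. As $\varepsilon\to0$,
$$\varepsilon^{-1}(f^2+\varepsilon g)\to u^2+g(y)\qquad\text{on }\Omega\times\mathbb R .$$
The set $\{u^2+g(y)\le0\}$ is regular, and shrinking $u$ to $0$ is a proper deformation retraction onto $M$. By Lemma 1, $P\{f^2+\varepsilon g\le0\}\ge P(M)$ for small $\varepsilon$. The polynomial $f^2+\varepsilon g$ has degree at most $d$, so (7) completes the proof. ∎

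### A family of profiles

Fix an integer $0\le m\le N$. Put $A_0=1$ and define
$$A_l=\begin{cases}\displaystyle 2^{-l}E_l+t\sum_{j=1}^{l-1}2^{-j}E_jA_{l-j},&1\le l\le m,\\[3mm] \displaystyle\sum_{j=1}^l2^{-j}E_jA_{l-j},&l>m.\end{cases}$$
By induction, each $A_l$ is one-sided. The second line is Proposition 4. For the first line, apply Proposition 4 to $1,A_1^*,\dots,A_{l-1}^*$, and then apply $*$, using $E_j^*=E_j$.

Unrolling the recursion shows that $2A_n$ is the generating function of the following random variable $\xi_m$.

1. Choose a uniformly random subset $S\subset\{1,\dots,N\}$. It cuts $[0,n]$ into intervals of lengths $j_1,\dots,j_r$.
2. Given $S$, choose independent variables $Y_i$ with generating functions $E_{j_i}$.
3. Put $C_m=|S\cap[1,m]|$ and $\xi_m=\sum_iY_i+\max(C_m-1,0)$.

In particular $A_n(1)=\frac12$. So $B=A_n+A_n^*$ is two-sided and $B(1)=1$. Proposition 3 gives an asymptotically maximal sequence with
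$$b_q(\mathbb RZ_d)\ge\tfrac12\Pr(\xi_m=q)\,V_d-O(d^{n-1}).\tag{8}$$

### Choosing $m$

Put $R=\sum_i\big(Y_i-\frac{j_i-1}2\big)$. Given $S$, this variable is symmetric about $0$. Also $\mathbb ER^2\le n$, because $E_j$ has variance at most $j$. We have
$$\xi_m=R+\frac{N-C_N}{2}+\max(C_m-1,0).$$
The variable $C_m-C_N/2$ has mean $m/2-N/4$ and variance $N/16$. With $\mu_m=N/4+m/2$, the triangle inequality in $L^2$ gives
$$\mathbb E(\xi_m-\mu_m)^2\le\big(\sqrt n+\tfrac14\sqrt n+1\big)^2\le4n.\tag{9}$$
Moreover, by symmetry,
$$\Pr(\xi_0\le N/4)\ge\Pr(C_N\ge N/2,\ R\le0)\ge\tfrac14.\tag{10}$$

By Poincaré duality we may assume $N/4\le q\le N/2$. Suppose first that $N/4\ge6\sqrt n$. Let $m_+$ be the least $m$ with $\mu_m\ge q+6\sqrt n$; then $m_+\le N$. Let $m_-$ be the greatest $m\ge0$ with $\mu_m\le q-6\sqrt n$, or $0$ if there is none. Then $m_+-m_-\le24\sqrt n+2$. By (9), (10) and Chebyshev's inequality,
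$$\Pr(\xi_{m_-}\le q\le\xi_{m_+})\ge\tfrac14-\tfrac19>\tfrac18 .$$

All the $\xi_m$ are defined on one probability space, and $\xi_{m+1}-\xi_m\in\{0,1\}$. On the event above, therefore, $\xi_m=q$ for some $m\in[m_-,m_+]$. It follows that one fixed $m$ satisfies
$$\Pr(\xi_m=q)\ge\frac1{8(24\sqrt n+3)} .$$

Only finitely many $n$ remain. For these, $A_n\ge2^{-n}E_n$ has a positive coefficient in every degree from $0$ to $N$. Theorem C now follows from (8). ∎

**Remark.** Take $m=0$. By (9), all but a fraction $4/\lambda^2$ of the homology of these hypersurfaces lies, asymptotically, in degrees within $\lambda\sqrt n$ of $N/4$ or $3N/4$. So the homology of an asymptotically maximal hypersurface can lie almost entirely in degrees where the normalized Hodge numbers are exponentially small.

## 6. Proof of Theorem D

### A primitive patchwork that misses a hyperplane

Cut the simplex $\Delta=\{v\in\mathbb R_{\ge0}^{n+1}:\sum v_i=1\}$ by all the hyperplanes
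$$\sum_{i\in I}v_i=\tfrac12,\qquad I\subset\{0,\dots,n\}.$$
This subdivision has rational vertices. It is regular, because it is induced by the convex function $\sum_I\big|\sum_{i\in I}v_i-\frac12\big|$.

By the Knudsen–Mumford–Waterman theorem [KKMS, Chapter III, Theorem 4.1], some dilation of any lattice polyhedral complex has a projective unimodular triangulation. A projective refinement of a regular subdivision is regular. So, for some even $d$, the simplex $d\Delta$ has a regular unimodular triangulation that refines the dilated subdivision.

Give every vertex the sign $+$, and let $Z$ be the resulting primitive patchwork. In Viro's model, $\mathbb{RP}^n=\{x\in\mathbb R^{n+1}:\sum|x_i|=d\}/\pm1$, triangulated by the reflected copies of $d\Delta$. A vertex $x$ has sign $\prod_{x_i<0}(-1)^{x_i}$. The hypersurface misses every simplex whose vertices all have the same sign.

By construction, the hyperplane $\Pi=\{\sum x_i=0\}$ is a subcomplex. At each of its vertices $\sum_{x_i<0}|x_i|=d/2$, so they all have the sign $(-1)^{d/2}$. Hence the hypersurface lies in the contractible set $\mathbb{RP}^n\setminus\Pi$. By Viro's theorem,
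$$H_q(\mathbb RZ)\to H_q(\mathbb{RP}^n)\quad\text{is zero for all }q\ge1.\tag{11}$$

### The differentials

Deducing non-degeneration from (11) is the easy direction of Chenal's criterion [Ch]. We give the argument in order to locate the differentials.

Let $T\subset\mathbb{TP}^n$ be the tropical hypersurface. Give $\mathbb{TP}^n$ the cell structure cut out by $T$ and the toric strata. For a cell $\sigma$, let $\mathcal V_\sigma$ be the tangent lattice of its stratum, reduced modulo $2$.

The cosheaf of group algebras $\mathbb F_2[\mathcal V_\sigma]$ gives the cellular chain complex of $\mathbb{RP}^n$. Filter it by the powers of the augmentation ideal. The graded pieces are $\bigwedge^p\mathcal V_\sigma$ [RS, Section 4.1]. The first page is therefore the tropical homology of $\mathbb{TP}^n$, which is $\mathbb F_2$ for $0\le p=q\le n$ and zero otherwise. So this ambient spectral sequence degenerates at the first page.

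The space $\mathcal K_p(\sigma)$ of [RS] is spanned by sums over affine subspaces of dimension $p$. It therefore lies in the $p$-th power of the augmentation ideal. Thus the inclusion of chain complexes is filtered. On first pages it induces the natural map
$$H_q(T;\mathcal F_p)\to H_q(\mathbb{TP}^n;\mathcal F_p).$$
By the tropical Lefschetz theorem [ARS] and universal coefficients, this map is an isomorphism for $p+q<N$.

Let $1\le q<N/2$, and let $\gamma$ generate the group $E^1_{q,q}\cong\mathbb F_2$ of $T$. By [RS, Lemma 5.1], $E^1_{i,p}=0$ unless $i=p$ or $i+p=N$. So the only differential that can be non-zero on $\gamma$ is $\partial_{N-2q+1}$.

Suppose that this differential also vanished on $\gamma$. Then $\gamma$ would be represented by a cycle in $C_q(T;\mathcal K_q)$. The image of this cycle would be non-zero on the limit page of the ambient sequence, and hence non-zero in $H_q(\mathbb{RP}^n)$. This contradicts (11).

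For $n\ge4$ we may take $q=1$, and then $r=N-1\ge2$. So the spectral sequence does not degenerate at the second page. ∎
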